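\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\LI}{\mathcal{L}}
\newcommand{\Eis}{\mathscr{E}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\Cusp}{\mathbf{S}}
\newcommand{\cf}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
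\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Exceptional zeros of Artin twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F41, 11F67, 11F80, 11G40}

\begin{abstract}
We prove the exceptional zero conjecture for the cyclotomic $p$-adic $L$-function of a modular elliptic curve over a totally real field, twisted by a totally odd irreducible two-dimensional Artin representation. The prime $p\ge5$ is assumed to be ordinary for the curve, and unramified in the field and in the representation. The zero may have any order, and a single prime above $p$ may contribute twice to it.
\end{abstract}

\maketitle
\tableofcontents

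\section{Introduction}
If an elliptic curve $E_{/\Q}$ has split multiplicative reduction at $p$, its $p$-adic $L$-function vanishes at $s=1$ regardless of the value of $L(E,1)$, because an Euler factor in the interpolation formula is zero. Mazur, Tate and Teitelbaum \cite{MTT} predicted, and Greenberg and Stevens \cite{GS} proved, that the missing value reappears in the derivative:
\[
L_p'(E,1)=\frac{\log_p(q_E)}{\ord_p(q_E)}\cdot\frac{L(E,1)}{\Omega_E},
\]
where $q_E$ is the Tate period. Greenberg \cite{Gre} extended the conjecture to ordinary motives. Each vanishing Euler factor should force one zero, and the next Taylor coefficient should be the complex $L$-value multiplied by an $\LI$-invariant.

The motives that govern the arithmetic of $E$ over larger fields are its twists by Artin representations. Over a totally real base field, two kinds of twists have been studied:
\begin{itemize}
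\item twists by characters, for which exceptional zero formulas are due to Mok \cite{Mok}, Spie\ss\ \cite{Sp} and Barrera--Dimitrov--Jorza \cite{BDJ};
\item twists by induced representations. Delbourgo \cite{Del} proved the conjecture over the layers of a false Tate tower under an inertness condition on $p$. Deppe \cite{Dep} obtained the lower bound on the order of vanishing for modular elliptic curves over any number field, and Gehrmann \cite{Geh} studied automorphic $\LI$-invariants under abelian base change.
\end{itemize}
In these situations a zero of higher order splits into simple zeros, attached to distinct primes of a field over which the twist is abelian. For a general two-dimensional representation $\rho$ one meets two difficulties:
\begin{itemize}
\item[($i$)] the modular form attached to $\rho$ has weight one, so it does not contribute to Betti cohomology, and modular symbols are not available;
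\item[($ii$)] a prime whose Frobenius is scalar in $\rho$ can produce a \emph{double} zero. The leading term of the two-variable $p$-adic $L$-function should then be a binary quadratic form, and the improved $p$-adic $L$-functions of Greenberg and Stevens see only two of its three coefficients.
\end{itemize}
In this article we prove the conjecture for totally odd two-dimensional twists over totally real fields. To our knowledge, no formula for a zero of order at least two was known for tetrahedral, octahedral or icosahedral $\rho$, even over $\Q$.

\subsection{The $p$-adic $L$-function of an Artin twist}\label{introL}
Let $F$ be a totally real field of degree $d$ and let $p\ge5$ be a prime unramified in $F$. We consider
\begin{itemize}
\item a modular elliptic curve $E_{/F}$ with good ordinary or multiplicative reduction at every $\p\mid p$;
\item an irreducible, totally odd Artin representation $\rho\colon G_F\to\GL_2(\C)$, unramified at every $\p\mid p$.
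\end{itemize}
Write $\alpha_\p$ for the unit root of $E$ at $\p$, so that $\alpha_\p=\pm1$ if the reduction is multiplicative, and $\zeta_\p^+,\zeta_\p^-$ for the eigenvalues of $\rho(\Frob_\p)$. Let $\Omega$ be $\pi^{2d}$ times the Petersson norm of the newform of $E$. The ratios $L(E,\rho\otimes\chi,1)/\Omega$, for $\chi$ of finite order, are algebraic by a theorem of Shimura \cite{Sh}.

Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $F$. The $p$-adic $L$-function $\mathscr{L}_p(E,\rho)$ is the Rankin--Selberg convolution of Hida \cite{Hi91} and Panchishkin \cite{Pa}. We normalize it by requiring that
\begin{equation}\label{interpolation}
\mathscr{L}_p(E,\rho)(\chi)=\tau(\chi)^2\cdot\prod_{\p\mid p}\big(\alpha_\p^2\zeta_\p^+\zeta_\p^-\big)^{-n}\cdot\frac{L(E,\rho\otimes\chi,1)}{\Omega}
\end{equation}
for almost all finite order characters $\chi$ of $\Gamma$, where $p^n$ is the conductor of $\chi$ and $\tau(\chi)$ is its Gauss sum. A construction is included in Section \ref{construction}. We denote by $L_p(E,\rho,s)$ its value at the character $\q\mapsto\langle\Nm\q\rangle^{1-s}$.

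\subsection{The exceptional zero formula}
The Euler factor at $\p$ for the trivial character is
\[
e_\p=\begin{cases}
\prod_\pm\big(1-(\alpha_\p\zeta_\p^\pm)^{-1}\big)&\text{if $E$ is multiplicative at $\p$},\\
\prod_\pm\big(1-(\alpha_\p\zeta_\p^\pm)^{-1}\big)\big(1-\alpha_\p^{-1}\zeta_\p^\pm\big)&\text{if $E$ is good at $\p$}.
\end{cases}
\]
Let $m_\p\in\{0,1,2\}$ be the number of factors that vanish, and $e_\p^*$ the product of the others. We put
\[
S=\{\p\mid p\ :\ m_\p>0\},\qquad r=\sum_{\p\in S}m_\p.
\]
For $\p\in S$ the curve has multiplicative reduction, and $m_\p$ is the multiplicity of $\alpha_\p$ as an eigenvalue of $\rho(\Frob_\p)$. The Tate period $q_\p\in F_\p^\times$ defines
\[
\LI_\p(E)=\frac{\log_p\big(\Nm_{F_\p/\Q_p}(q_\p)\big)}{\ord_\p(q_\p)}.
\]

\begin{thmx}[Theorem \ref{main}]\label{thmA}
The function $L_p(E,\rho,s)$ vanishes to order at least $r$ at $s=1$, and
\[
\frac{1}{r!}\,L_p^{(r)}(E,\rho,1)=\prod_{\p\in S}\LI_\p(E)^{m_\p}\cdot\prod_{\p\mid p}e_\p^*\cdot\frac{L(E,\rho,1)}{\Omega}.
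\]
\end{thmx}

\begin{remark}
We do not assume that $\rho$ is self-dual, and there is no hypothesis on residual representations, on $p$-adic regulators or on the Leopoldt defect of $F$. When $F_\p=\Q_p$ one knows that $\LI_\p(E)\neq0$ \cite{BDGP}. Hence, if $p$ splits completely in $F$, the order of vanishing is exactly $r$ if and only if $L(E,\rho,1)\ne0$. The primes $2$ and $3$, and those ramified in $F$ or in $\rho$, are not treated here.
\end{remark}

\subsection{Outline of the proof}
The proof has three steps.

\subsubsection{One weight variable for each exceptional prime}
The $p$-adic $L$-function is obtained by multiplying the weight one form $g$ of $\rho$ with a family of Eisenstein series and projecting onto the eigenform of $E$. Moving this eigenform in its Hida family gives a power series $\mathbf{L}(s,t)$, with $t=(t_\p)_{\p\in S}$, such that $\mathbf{L}(s,0)$ equals $L_p(E,\rho,1+s)$ up to a unit. Along each of the hyperplanes $t_\p=\pm s$ an Euler factor can be split off. The idea of improving a $p$-adic $L$-function one prime at a time comes from \cite{BDJ}.

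\subsubsection{Logarithmic forms}
When $m_\p=2$ we also need the derivative of $\mathbf L$ transverse to these hyperplanes. It is supplied by a non-classical $p$-adic modular form. For $F=\Q$ the statement is that, if $\rho(\Frob_p)$ is scalar and $\sum b_nq^n$ is the $p$-stabilization of $g$ with its bad tame Euler factors removed, then
\[
\sum_{n\geq1}b_n\log_p(n)\,q^n
\]
is a $p$-adic modular form. In general we need products of such logarithms over several primes (Theorem \ref{logforms}). We obtain them from a singularity of the ordinary deformation ring, by combining the ``doubling'' of Calegari and Geraghty \cite{CG} with a Cohen--Macaulay argument of Snowden \cite{Sn}. Over $\Q$, deformations of weight one forms with scalar Frobenius were studied by Darmon--Lauder--Rotger \cite{DLR} and Betina--Maksoud--Pozzi \cite{BMP}.

\subsubsection{Interpolation in the weight variables}
The first two steps determine the leading behaviour of $\mathbf L$ modulo the polynomials $(t_\p^2-s^2)^{m_\p}$. Their degrees are twice the expected orders of vanishing, so Hermite interpolation recovers the leading term of $\mathbf L$ itself.

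\section{Notations and setup}
We keep the hypotheses of Section \ref{introL} and fix an isomorphism $\overline{\Q}_p\cong\C$. The letter $\OO$ denotes the ring of integers of a sufficiently large finite extension of $\Q_p$. In $\GL_2$ we write $Z$ for the centre, $N$ for the upper unipotent subgroup, and
\[
\mathbf{d}(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \mathbf{n}(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

\medskip\noindent\textbf{The base field.}
Let $\A$, $\A^\infty$ and $\A^{p,\infty}$ be the adeles, the finite adeles, and the finite adeles away from $p$ of $F$. We put $F_p=F\otimes\Q_p$ and $\OO_p=\prod_{\p\mid p}\OO_\p$, and let $\psi$ be the standard additive character of $\A/F$. Hecke characters are identified with Galois characters by sending uniformizers to arithmetic Frobenius elements. For $\p\mid p$ we use $p$ as a uniformizer of $F_\p$, and we set
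\[
\ell_\p=\log_p\circ\,\Nm_{F_\p/\Q_p}\colon F_\p^\times\to\Q_p,\qquad\text{so that}\quad\ell_\p(p)=\ell_\p(-1)=0.
\]
The characteristic functions of $\OO_\p$ and $\OO_\p^\times$ are $\cf_\p$ and $\cf_\p^\times$, and $\OO_\p^\times$ has volume one.

\medskip\noindent\textbf{Cyclotomic characters.}
The maps $\ell_\p$ are the local components of a homomorphism $\ell\colon\Gamma\to\Q_p$. The character $\chi_s=\exp(s\ell)$ sends a prime $\q\nmid p$ to $\langle\Nm\q\rangle^{-s}$. Thus $L_p(E,\rho,1+s)=\mathscr{L}_p(E,\rho)(\chi_s)$. The Gauss sum of a finite order character is $\tau(\chi)=\prod_{\p\mid p}\epsilon(0,\chi_\p^{-1},\psi_\p)$.

\medskip\noindent\textbf{Automorphic representations.}
Let $\pi_E$ be the unitary cuspidal representation of $\GL_2(\A)$ attached to $E$, and $\mathfrak f$ the prime-to-$p$ part of its conductor. By the strong Artin conjecture for totally odd representations \cite{PS}, $\rho$ corresponds to a cuspidal representation $\pi_\rho$ of parallel weight one with central character $\omega=\det\rho$. Both representations are tempered. We fix a proper ideal $\n$ prime to $p$ and divisible by $\mathfrak f$, by the different of $F$ and by the conductor of $\rho$.

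\medskip\noindent\textbf{Exceptional primes.}
For $\p\in S$ we label the eigenvalues so that $\zeta_\p^+=\alpha_\p$. We put $S_2=\{\p\in S: m_\p=2\}$, and $m_J=\sum_{\p\in J}m_\p$ for $J\subseteq S$. If $\p\in S_2$, then $\rho(\Frob_\p)$ is the scalar $\alpha_\p$ and $\omega_\p=1$.

\section{Families of $p$-adic modular forms}

\subsection{Fourier expansions}
By a \emph{classical form} of weight $k\ge1$ we mean a holomorphic automorphic form $h$ on $\GL_2(\A)$ of parallel weight $k$, invariant under $N(\OO_p)$ and under the identity component of the archimedean centre. For $y_\infty\gg0$ it has an expansion
\[
h\begin{pmatrix}y&x\\0&1\end{pmatrix}=|y|^{k/2}\Big(a_0(h,y^\infty)+\sum_{\xi\gg0}a(h,\xi y^\infty)\,e^{-2\pi\Tr(\xi y_\infty)}\psi(\xi x)\Big).
\]
We identify $h$ with the pair of $p$-adically bounded functions $a_0(h,\cdot)$ and $a(h,\cdot)$ on $(\A^\infty)^\times$. If $h$ is cuspidal, then
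\begin{equation}\label{product}
a(hh',y)=a(h,y)\,a_0(h',y)+\sum_{\substack{\xi+\xi'=1\\ \xi,\xi'\gg0}}a(h,\xi y)\,a(h',\xi'y).
\end{equation}
If $h$ is a pure tensor in an irreducible automorphic representation, then $a(h,y)=\prod_va_v(y_v)$, where $|\cdot|^{k/2}a_v$ belongs to the local Kirillov model. We call $a_v$ the \emph{component} of $h$ at $v$.

For each tame level, take the closure of the span of the classical forms of all weights inside the bounded $\C_p$-valued functions. Let $\MM$ be the union of these closures, and let $\Cusp\subseteq\MM$ be the ideal obtained in the same way from cusp forms. Both spaces are stable under the following operators:
\begin{itemize}
\item for $z\in\OO_p\cap F_p^\times$, the operator $U_z$ with $a(U_zh,y)=\cf_{\OO_p}(y_p)a(h,yz)$ and $a_0(U_zh,y)=a_0(h,yz)$; we write $U_\p$ when $z$ is the uniformizer at $\p$;
\item for a continuous function $\phi$ on $\OO_\p^\times$, extended by zero, the operator $\theta_\phi$ with $a(\theta_\phi h,y)=\phi(y_\p)a(h,y)$ and $a_0(\theta_\phi h,y)=0$; we write $h^{[\p]}$ when $\phi=\cf_\p^\times$;
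\item for $s\in\Z_p$, the twist by $\chi_s$, which multiplies the expansion by $\chi_s(y)$.
\end{itemize}
Indeed, $U_z$, and $\theta_\phi$ for locally constant $\phi$, are given in each weight by elements of the group algebra of $\GL_2(F_p)$. The remaining cases follow by uniform approximation.

We use the $q$-expansion principle in the following form (\cite{Ka}, Section 1.9; \cite{Hi04}, Section 4.2). Let $x\in\GL_2(\A^{p,\infty})$ act in weight $k$ by $|\det x|^{-k/2}$ times right translation. \emph{This action extends to an action on $\MM$ by isometric ring automorphisms preserving $\Cusp$.} By continuity it commutes with $U_z$ and $\theta_\phi$. The \emph{central character} of a $p$-adic form always refers to the centre of $\GL_2(\A^{p,\infty})$. Twisting by $\chi_s$ multiplies it by $\chi_s^2$.

\begin{lemma}\label{measures}
Let $\Delta\cong\Z_p$ and let $\mathbf a\colon(\A^\infty)^\times\to\OO[[\Delta]]$ be a function. Suppose that for almost all finite order characters $\vartheta$ of $\Delta$ the function $\vartheta\circ\mathbf a$ is the expansion of a classical form with $a_0=0$, whose tame level and central character do not depend on $\vartheta$. Then, for every continuous homomorphism $l\colon\Delta\to\Q_p$, the coefficients of the power series $\int_\Delta\exp(sl)\,\mathrm d\mathbf a$ belong to $\MM$ and have the same central character. They belong to $\Cusp$ if the classical forms are cuspidal.
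\end{lemma}
\begin{proof}
If no character is excluded, the integral of a locally constant function is a sum of classical forms. Hence $\mathbf a$ is a bounded measure with values in $\MM$, respectively in $\Cusp$, and we integrate the powers of $l$. In general, we first multiply $\mathbf a$ by a non-zero element of $\OO[\Delta]$ killed by the excluded characters. This multiplies the power series by a non-zero scalar series, which we can then divide out.
\end{proof}

\subsection{Forms of weight one}
Unless stated otherwise, a form in an irreducible representation has the normalized spherical component at $\q\nmid\n p$, and the component $\cf_{\OO_\q^\times}$ at $\q\mid\n$. For a collection $a=(a_\p)_{\p\mid p}$ of functions on the groups $F_\p^\times$, let $g[a]$ be the product of the $a_\p$ with these components of $\pi_\rho$ away from $p$. It is a classical cusp form, of central character $\omega|\cdot|^{-1}$, if each $a_\p$ is one of
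\[
\cf_\p^\times,\qquad a_\p^\pm=(\zeta_\p^\pm)^{\ord_\p}\cf_\p,\qquad a_\p^\sharp=(1+\ord_\p)\,a_\p^+\quad(\p\in S_2).
\]

For a finite order character $\chi$ of $\Gamma$ put $\eta^+=\chi$ and $\eta^-=\omega^{-1}\chi^{-1}$. The normalized induction $I_\chi=\Ind(\eta^+,\eta^-)$ is irreducible. It is realized by Eisenstein series, and its vectors of weight one are holomorphic because $\eta^+/\eta^-$ is totally odd. Let $\Eis_\chi[b]$ be the weight one form in $I_\chi$ with components $b=(b_\p)_{\p\mid p}$ above $p$. Its tame level is bounded independently of $\chi$. Its constant term $a_0$ vanishes, since a compactly supported Kirillov function has trivial image in the Jacquet module.

If each $b_\p$ is one of $\cf_\p^\times$ and $\eta^\pm_\p\cf_\p$, the Fourier coefficients are the values at $\chi$ of elements of $\OO[\Gamma]$. Lemma \ref{measures} then gives $\Eis_s[b]\in\MM[[s]]$, of central character $\omega^{-1}|\cdot|^{-1}$, for any choice of components among
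\[
\cf_\p^\times,\qquad b_\p^+=\exp(s\ell_\p)\cf_\p,\qquad b_\p^-=\omega_\p^{-1}\exp(-s\ell_\p)\cf_\p.
\]
At $s=0$ and for $\p\in S_2$ we may also use the spherical component $b_\p^\sharp=(1+\ord_\p)\cf_\p$.

\subsection{The Hida family of the elliptic curve}
We recall three results of Hida (\cite{Hi89a}, Theorems 2.3 and 2.4; \cite{Hi91}, Section 3; \cite{Hi89b}).
\begin{itemize}
\item The projector $e=\lim U_p^{n!}$ exists on $\Cusp$. The part of $e\Cusp$ of tame level $K_1(\mathfrak f)$ is $\Hom_{\mathrm{cont}}(\mathbf h,\C_p)$, where $\mathbf h$ is the nearly ordinary Hecke algebra.
\item The algebra $\mathbf h$ is finite over the Iwasawa algebra $\mathbf\Lambda$ through which the centre and $\OO_p^\times$ act. By the control theorem and multiplicity one, it is \'etale over $\mathbf\Lambda$ at the point defined by the ordinary stabilization $f$ of the newform of $E$.
\item The completed local ring of $\mathbf h$ at $f$ carries a deformation of $V_p(E)$. Its restriction to $G_{F_\p}$ has a free quotient of rank one, whose character $\delta_\p$ is given by $z\mapsto U_z$.
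\end{itemize}

Let $R=\C_p[[s,(t_\p)_{\p\in S}]]$, with maximal ideal $\m$, and set $t_\p=0$ for $\p\notin S$. For a quotient $B$ of $R$ put $\MM_B=\varprojlim\MM\otimes B/\m^nB$, and define $\Cusp_B$ likewise. We say that $h\in\Cusp_B$ \emph{has weight $t$} if its central character is $|\cdot|^{-2}$ and
\[
U_zh=\exp\Big(\sum_\p t_\p\ell_\p(z_\p)\Big)\cdot h\qquad\forall\ z\in\OO_p^\times.
\]
These conditions define a homomorphism $\mathbf\Lambda\to R$. By \'etaleness, $\mathbf h\otimes_{\mathbf\Lambda}R$ has a direct factor $R$ corresponding to $f$. We denote by $\boldsymbol\alpha_\p\in\C_p[[t]]$ the image of $U_\p$ in this factor.

\begin{definition}
Let $h\in\Cusp_B$ have weight $t$. Averaging $h$ over $K_1(\mathfrak f)$ and applying $e$ gives an $R$-linear map $\mathbf h\otimes_{\mathbf\Lambda}R\to B$. We let $\lambda(h)\in B$ be its value on the idempotent of $f$.
\end{definition}

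The functional $\lambda$ is $B$-linear, commutes with passage to quotients of $B$, and satisfies
\begin{equation}\label{lambdaU}
\lambda(U_\p h)=\boldsymbol\alpha_\p\cdot\lambda(h).
\end{equation}
For $B=\C_p$ it is bounded. On classical forms of weight two it is the coefficient of $f$ in the ordinary projection of the average.

The $\LI$-invariants enter through the following form of the Galois-theoretic computation in \cite{GS}.

\begin{lemma}\label{Linv}
For $\p\in S$ put $u_\p=1-\alpha_\p/\boldsymbol\alpha_\p$. Then $u_\p=t_\p v_\p$ for a power series $v_\p$ with $v_\p(0)=-\LI_\p(E)$.
\end{lemma}
\begin{proof}
We may work over $R_0=\OO[1/p][[t]]$, with maximal ideal $\m_0$. Put $X=\boldsymbol\alpha_\p/\alpha_\p-1$ and $\mathfrak a=(X,t_\p)$. The Galois representation over $R_0$ has cyclotomic determinant, so it defines a class in $\mathrm H^1(F_\p,R_0(\delta_\p^{-2})(1))$. Modulo $\m_0$ this is a non-zero multiple of the Kummer class of $q_\p$. Moreover,
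\[
\delta_\p^{-2}\equiv1-2(X\ord_\p+t_\p\ell_\p)\pmod{\mathfrak a^2}.
\]
The obstruction to lifting a class from $R_0/\mathfrak a$ to $R_0/\m_0\mathfrak a$ is therefore the cup product of its reduction modulo $\m_0$ with $-2(X\ord_\p+t_\p\ell_\p)$. It vanishes for our class, so local class field theory gives
\[
X\ord_\p(q_\p)+t_\p\ell_\p(q_\p)\in\m_0X+\m_0t_\p.
\]
Hence $X\in t_\p\cdot(-\LI_\p(E)+\m_0)$. We conclude because $u_\p=X/(1+X)$.
\end{proof}

\section{Logarithmic forms}
This section provides the non-classical forms needed at the primes of $S_2$.

\begin{theorem}\label{logforms}
For every $\p\mid p$ choose $a_\p\in\{a_\p^+,a_\p^-\}$. Choose a function $\phi_\p\in\{1,\ord_\p,\ell_\p\}$ for $\p\in S_2$, and put $\phi_\p=1$ for $\p\notin S_2$. Then $g[(\phi_\p a_\p)_\p]$ belongs to $\Cusp$ and has central character $\omega|\cdot|^{-1}$.
\end{theorem}

The proof depends on whether the reduction $\bar\rho$ is absolutely irreducible.

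\subsection{The residually reducible case}
Suppose that it is not. As $p\ge5$, the projective image of $\rho$ is then dihedral of order $2p^n$ for some $n\geq1$, and complex conjugations map to reflections. Thus $\rho=\Ind_K^F\varphi$ for a CM extension $K/F$ unramified above $p$. Every $\p\in S_2$ splits in $K$ as $\mathfrak P\overline{\mathfrak P}$, and $\varphi(\mathfrak P)=\varphi(\overline{\mathfrak P})=\alpha_\p$.

We argue by induction on the size of $T=\{\p:\phi_\p=\ell_\p\}$. If $T$ is empty the form is classical. Otherwise, consider the homomorphism
\[
\widehat{\OO}_K^\times\longrightarrow\Q_p,\qquad z\longmapsto\sum_{\p\in T}\ell_\p\big(z_{\mathfrak P}/z_{\overline{\mathfrak P}}\big).
\]
It kills $\OO_F^\times$, hence $\OO_K^\times$. So it extends uniquely to a homomorphism $l$ on the idele class group of $K$, and $l$ is trivial on $\A^\times$. Let $\Delta\cong\Z_p$ be its image. For all finite order characters $\vartheta$ of $\Delta$, with at most one exception, the automorphic induction of $\varphi\vartheta$ is cuspidal of weight one with central character $\omega$. In it we choose the form whose component at $\p\mid p$ is
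\begin{itemize}
\item $(\vartheta_{\mathfrak P}-\vartheta_{\mathfrak P}^{-1})\,a_\p$, if $\p\in T$;
\item the $U_\p$-eigenvector deforming $a_\p$, if $\phi_\p=1$;
\item the spherical vector minus that eigenvector, if $\phi_\p=\ord_\p$.
\end{itemize}
The last two choices make sense because $\vartheta$ is unramified outside $T$. The Fourier coefficients are the values at $\vartheta$ of elements of $\OO[\Delta]$, so Lemma \ref{measures} applies. The coefficient of $s^{|T|}$ in the resulting series is $2^{|T|}$ times the desired function, with $\ell_\p$ replaced by $l_{\mathfrak P}$ for each $\p\in T$. As $l_{\mathfrak P}-\ell_\p$ is a multiple of $\ord_\p$, the induction hypothesis finishes the proof in this case.

\subsection{Local deformation rings}
For the rest of the section $\bar\rho$ is absolutely irreducible. The extension $F(\mu_p)/F$ has degree $p-1\geq4$ and is totally ramified above $p$. It is therefore linearly disjoint from the splitting field of $\rho$, and $\bar\rho$ satisfies the Taylor--Wiles hypothesis, including the supplementary condition for $p=5$.

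To work in weight two we put $\rho'=\rho\otimes\chi_{-1/2}$. Its determinant is the cyclotomic character times a totally even character $\omega'$ of finite order. Define a character $\delta'_\p$ of $F_\p^\times$ by $\delta'_\p\cf_\p=\chi_{-1/2}\,a_\p$.

Let $\Sigma$ be the set of primes dividing $\n p$. For $v\in\Sigma$ let $R_v$ be the universal lifting ring over $\OO$ of $\bar\rho|_{G_{F_v}}$ with determinant $\det\rho'$. For $v\mid\n$ put $A_v=R_v$. For $\p\mid p$ let $A_\p$ be the $R_\p$-algebra classifying pairs $(\varrho,\delta)$, where $\varrho$ is such a lift and $\delta$ is a character lifting the reduction of $\delta'_\p$, subject to the condition that
\begin{equation}\label{minors}
\text{all $2\times2$ minors of }\big(\varrho(\sigma)-\delta(\sigma)\ \big|\ \varrho(\sigma')-\delta(\sigma')\big)\text{ vanish, for }\sigma,\sigma'\in G_{F_\p}.
\end{equation}
This condition holds whenever $\varrho$ has $\delta$ as a quotient. Write $\widehat A_v$ for the completion of $A_v[1/p]$ at the point given by $\rho'$ and $\delta'_\p$.

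\begin{lemma}\label{localrings}
\begin{enumerate}
\item For $v\mid\n$ the ring $\widehat A_v$ is a power series ring of dimension $3$.
\item For $\p\mid p$ the ring $\widehat A_\p$ has dimension $2[F_\p:\Q_p]+3$. It is a power series ring if $\zeta_\p^+\neq\zeta_\p^-$.
\item If $\zeta_\p^+=\zeta_\p^-$, then $\widehat A_\p$ is the completion at the origin of the variety of $2\times2n$ matrices of rank at most one, where $n=[F_\p:\Q_p]+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each completed ring represents the corresponding deformation problem in characteristic zero (\cite{Ki}, Section 2.3). Since $\rho$ has finite image, local duality gives $\mathrm H^2(F_v,\mathrm{ad}\,\rho)=0$. This proves the first claim.

If $\zeta_\p^+\ne\zeta_\p^-$, some entry in \eqref{minors} is a unit, and the condition says that $\varrho$ has a unique stable line with quotient $\delta$. The problem is unobstructed. The line, the character $\delta$ and the off-diagonal cocycle contribute $1$, $n$ and $n$ parameters.

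If $\zeta_\p^+=\zeta_\p^-$, then $\delta^{-1}\varrho$ deforms the trivial representation. It factors through the maximal pro-$p$ quotient of $G_{F_\p}$, which is free on generators $\sigma_1,\dots,\sigma_n$ because $\mu_p\not\subset F_\p$. The matrices $Y_i=\delta^{-1}\varrho(\sigma_i)-1$ may be chosen freely, and they determine $(\varrho,\delta)$ as the determinant of $\varrho$ is fixed. The columns of any $\delta^{-1}\varrho(\sigma)-1$ lie in the span of the columns of the $Y_i$. So \eqref{minors} amounts to the vanishing of the $2\times2$ minors of $(Y_1|\cdots|Y_n)$, and this variety has dimension $2n+1$.
\end{proof}

We recall that the variety of matrices of rank at most one is normal, Cohen--Macaulay, and smooth away from the origin \cite{BV}.

\subsection{The Hecke algebra at the weight one point}
Consider the nearly ordinary cusp forms of weight two, tame level $K_1(\n)$ and nebentypus $\omega'$ that are fixed by the matrices which are upper unipotent modulo $p^n$. Let $\T_n$ be the $\OO$-algebra generated on this space by the operators $T_\q$, $\q\notin\Sigma$, and $U_z$. It is reduced and free over $\OO$.

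By a theorem of Wiles (\cite{Wi}, Theorem 3), the $p$-stabilization of the newform of $\rho$ given by $(a_\p)_\p$ lies in a Hida family. We twist the family by a character of $\Gamma$ to make its determinant equal to $\det\rho'$. As its weight two points are dense, we obtain a point $x_0$ of $\varprojlim\T_n$ with Galois representation $\rho'$ and with $U_z\mapsto\prod_\p\delta_\p'(z_\p)$. Let $\T$ be the local factor of $\varprojlim\T_n$ containing $x_0$. It is an algebra over $\Lambda=\OO[[1+p\OO_p]]$, a power series ring in $d$ variables. It carries a lift of $\bar\rho$ and characters $\delta_\p\colon z\mapsto U_z$. These satisfy \eqref{minors}, because they do so at every classical point \cite{Wi}.

\begin{proposition}\label{tangent}
Choose continuous homomorphisms $l_\p\colon F_\p^\times\to\Q_p$ for $\p\in S_2$. There is a continuous homomorphism
\[
\T\longrightarrow\OO[1/p][\eps_\p:\p\in S_2]/(\eps_\p^2:\p\in S_2)
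\]
which sends $\delta_\p$ to $\delta'_\p\cdot(1+\eps_\p l_\p)$ for $\p\in S_2$, and agrees with $x_0$ on the remaining $\delta_\p$ and on every $T_\q$.
\end{proposition}
\begin{proof}
We apply the Taylor--Wiles--Kisin method (\cite{Ki}, Sections 3.2--3.3; see \cite{Ger} for the $\Lambda$-adic version and \cite{EGS}, Section 6, for Shimura curves). Take a quaternion algebra over $F$ that is split at all finite places and at no more than one real place. Let $M$ be the inverse limit of the nearly ordinary middle degree homology groups of its Shimura sets or curves, with the levels and nebentypus above, localized at the maximal ideal of $\T$. By the Jacquet--Langlands correspondence $M$ is a faithful $\T$-module.

For a set $Q$ of Taylor--Wiles primes, with group of diamond operators $\Delta_Q$, the analogous module $M_Q$ is finite free over $\Lambda[\Delta_Q]$ and has coinvariants $M$. Here one uses that the maximal ideal is not Eisenstein, and that the isotropy groups have order prime to $p$ since $[F(\mu_p):F]>2$. The Hecke algebra of $M_Q$ satisfies \eqref{minors} as before, and $\Delta_Q$ acts through the Galois deformation ring. One can choose a sequence of sets $Q$, all of the same size $k$, such that the framed global deformation rings are quotients of
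\[
R_\infty=\Big(\widehat{\bigotimes}_{v\in\Sigma}R_v\Big)[[X_1,\dots,X_{k+|\Sigma|-1-d}]].
\]
Let $A_\infty$ be the $R_\infty$-algebra obtained by replacing each $R_v$ with $A_v$. Patching produces a finite $A_\infty$-module $M_\infty$ and elements $y_1,\dots,y_{k+4|\Sigma|-1}$ of $R_\infty$, namely the diamond and framing variables, such that
\begin{itemize}
\item $M_\infty$ is finite free over the power series ring $S_\infty=\Lambda[[y]]$;
\item there are a surjection $A_\infty/(y)\to\T$ and a compatible isomorphism $M_\infty/(y)\cong M$.
\end{itemize}
The operators $T_\q$ lie in the image of $R_\infty$.

Now invert $p$ and complete at $x_0$, indicating the result by a hat. By Lemma \ref{localrings}, $\widehat A_\infty$ is the completion of a product of determinantal varieties and an affine space. It is thus a Cohen--Macaulay domain, of dimension
\[
2d+3|\Sigma|+(k+|\Sigma|-1-d)=\dim\widehat S_\infty.
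\]
The module $\widehat M_\infty$ is non-zero and free over $\widehat S_\infty$. So it is a maximal Cohen--Macaulay $\widehat A_\infty$-module, and in particular it is faithful. It follows that $\widehat A_\infty$ is finite over $\widehat S_\infty$, and hence free, being Cohen--Macaulay. Therefore $D=\widehat A_\infty/(y)$ is finite free over $\widehat\Lambda$.

A minimal prime of $D$ lies over the generic point of $\widehat\Lambda$. There $\delta_\p\ne\delta'_\p$ for every $\p\mid p$, so the prime avoids the origin of each determinantal factor. Thus $\widehat A_\infty$ is regular at this prime, and $\widehat M_\infty$ is free there by the Auslander--Buchsbaum formula. Consequently the annihilator of $\widehat M$ in $D$ vanishes at every minimal prime. As $D$ is torsion-free over $\widehat\Lambda$, the annihilator is zero, and $D=\widehat\T$.

Define a homomorphism on $A_\infty$ by letting it agree with $x_0$ on $R_\infty$ and by sending the $\delta_\p$ to the characters in the statement. For $\p\in S_2$ the representation $\rho'|_{G_{F_\p}}$ is the scalar $\delta'_\p$. So all entries in \eqref{minors} are multiples of $\eps_\p$, the minors vanish, and the homomorphism is well defined. It kills the $y_i$, because they belong to $R_\infty$ and are killed by $x_0$. Hence it factors through $D=\widehat\T$. It is continuous because the quotient of $\T$ by a power of $\ker x_0$ is finite over $\OO$.
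\end{proof}

\begin{proof}[End of the proof of Theorem \ref{logforms}]
There is a function $\mathbf a\colon(\A^\infty)^\times\to\T$ whose value at a classical point is the expansion of the corresponding weight two form, with components $\delta_\p\cf_\p$ above $p$ and our standard components elsewhere. These forms have bounded tame level and the same central character.

A continuous linear functional $\T\to\OO$ is congruent, modulo any given power of $p$, to one that factors through some $\T_n$. The latter is a linear combination of classical points because $\T_n$ is reduced. Hence every continuous functional carries $\mathbf a$ to an element of $\Cusp$.

Let $T=\{\p:\phi_\p\neq1\}$, and apply Proposition \ref{tangent} with $l_\p=\phi_\p$ for $\p\in T$ and $l_\p=0$ otherwise. Taking the coefficient of $\prod_{\p\in T}\eps_\p$ and twisting by $\chi_{1/2}$ gives the desired form.
\end{proof}

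\section{Derivatives of Rankin--Selberg $p$-adic $L$-functions}

\subsection{Local zeta integrals}
Let $v$ be a place of $F$. For $W_0$ in the $\psi^{-1}$-Whittaker model of $\pi_{E,v}$, $W$ in the $\psi$-Whittaker model of $\pi_{\rho,v}$ and $\Phi\in I_{\chi,v}$, we set
\[
\Psi_v(W_0,W,\Phi)=\int_{Z(F_v)N(F_v)\backslash\GL_2(F_v)}W_0(x)W(x)\Phi(x)\,\mathrm dx.
\]
By temperedness the integral converges absolutely for all unitary $\chi_v$, and it defines a non-zero invariant trilinear form \cite{Ja}. The component of $\Phi$ at a finite place is given by the Jacquet integral
\begin{equation}\label{jacquet}
b(y)=\eta^-(y)\int_{F_v}\Phi(w\mathbf n(x))\psi(-xy)\,\mathrm dx.
\end{equation}

Fix $\p\mid p$, and allow $\chi_\p$ to be any unitary character with $\chi_\p(-1)=1$. The computation below is of a familiar type; compare \cite{Hs}. Let $\nu$ be the unramified character with $\nu(p)=\alpha_\p\Nm\p^{-1/2}$. For a vector of $\pi_{E,\p}$, let $j$ be the coefficient of $\nu|\cdot|^{1/2}$ in the germ at $0$ of its Kirillov function. The form $\Psi_\p$ corresponds to an equivariant map $\pr\colon\pi_{\rho,\p}\otimes I_{\chi,\p}\to\pi_{E,\p}$. If $W$ and $\Phi$ have components $a$ and $b$, we put
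\[
\mathcal B_\p(a,b)=j\big(\pr(W\otimes\Phi)\big).
\]
We also put $\gamma_\p(\chi)=\gamma(\tfrac12,\pi_{\rho,\p}\otimes\nu^{-1}\eta^-,\psi)$. Explicitly,
\begin{equation}\label{gamma}
\gamma_\p(\chi)=\begin{cases}
\epsilon(0,\chi_\p^{-1},\psi)^2\,(\alpha_\p^2\zeta_\p^+\zeta_\p^-)^{-n}&\text{if $\chi_\p$ has conductor $\p^n$, $n\geq1$},\\[4pt]
\displaystyle\prod_\pm\frac{1-(\alpha_\p\zeta_\p^\pm z)^{-1}}{1-\alpha_\p\zeta_\p^\pm z\,\Nm\p^{-1}}&\text{if $\chi_\p$ is unramified and $\chi_\p(p)=z$}.
\end{cases}
\end{equation}

\begin{lemma}\label{compact}
After scaling $\mathcal B_\p$ by a non-zero constant independent of $\chi_\p$, we have
\begin{equation}\label{localformula}
\mathcal B_\p(a,b)=\gamma_\p(\chi)\int_{F_\p^\times}a(y)\,b(-y)\,\alpha_\p^{-\ord_\p(y)}\,\mathrm d^\times y
\end{equation}
for all compactly supported components $a$ and $b$.
\end{lemma}
\begin{proof}
Let $W_m\in\pi_{E,\p}$ be the vector for which $wW_m$ has Kirillov function $\nu|\cdot|^{1/2}\cf_{\p^{-m}}$. For any $W'\in\pi_{E,\p}$ and $m\gg0$, the invariant pairing of $W_m$ and $W'$ is
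\[
\int W'(\mathbf d(y)w)\,\nu(y)|y|^{1/2}\,\mathrm d^\times y=\lim_{u\to0}\gamma(u,\pi_{E,\p}\otimes\nu^{-1},\psi)\int W'(\mathbf d(y))\,\nu^{-1}(y)|y|^{u-1/2}\,\mathrm d^\times y,
\]
by the local functional equation. The $\gamma$-factor has a simple zero at $u=0$, as $\nu^2\neq1$. The residue of the last integral is a fixed non-zero multiple of $j(W')$. We may therefore scale so that $\mathcal B_\p(a,b)=\Psi_\p(W_m,W,\Phi)$ for $m\gg0$.

By \eqref{jacquet}, the function $x\mapsto\Phi(w\mathbf n(x))$ has compact support. The vector $wW_m$ is a multiple of the translate of an Iwahori-fixed vector by $\mathbf d(p^m)$, so $W_m$ is fixed by $\mathbf n(x)$ for all $x$ in this support once $m\gg0$. Integrating over the big cell, we find
\[
\mathcal B_\p(a,b)=\int_{F_\p}\Phi(w\mathbf n(x))\int_{F_\p^\times}W(\mathbf d(y)w\mathbf n(x))\,\nu\eta^+(y)\,\mathrm d^\times y\,\mathrm dx.
\]
By the functional equation for $\pi_{\rho,\p}$, the inner integral equals
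\[
\gamma_\p(\chi)\int_{F_\p^\times}|y|^{1/2}a(y)\,\psi(xy)\,\nu^{-1}\eta^-(y)\,\mathrm d^\times y.
\]
We now integrate over $x$ using \eqref{jacquet}, and note that $|y|^{1/2}\nu^{-1}(y)=\alpha_\p^{-\ord_\p(y)}$.
\end{proof}

Put $\gamma_\p^*=e_\p^*\cdot L_\p(E,\rho,1)$, where $L_\p$ is the complex Euler factor. By \eqref{gamma}, this is the limit of $\gamma_\p(\chi)/(1-z^{-1})^{m_\p}$ as $z\to1$.

\begin{lemma}\label{values}
For trivial $\chi_\p$ we have
\[
\begin{array}{ll}
\mathcal B_\p(\cf_\p^\times,\cf_\p^\times)=\gamma_\p^*&\text{if }m_\p=0,\\[2pt]
\mathcal B_\p(a_\p^\pm,b_\p^\pm)=\mp\gamma_\p^*&\text{if }m_\p=1,\\[2pt]
\mathcal B_\p(a_\p^\sharp,\cf_\p)=\gamma_\p^*,\quad\mathcal B_\p(a_\p^+,b_\p^\sharp)=-\gamma_\p^*&\text{if }m_\p=2.
\end{array}
\]
\end{lemma}
\begin{proof}
The first line is Lemma \ref{compact}. For the others, let $\chi_\p$ be unramified with $z\neq1$ close to $1$. Then no product of a Satake parameter of $\pi_{\rho,\p}$ with one of $I_{\chi,\p}$ equals $\alpha_\p$. So the integral in \eqref{localformula} is defined for all $a$ and $b$, by summing the geometric series and their derivatives as rational functions.

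Both sides of \eqref{localformula} are $N(F_\p)$-invariant and transform under $\mathbf d(y)$ by $\nu(y)|y|^{1/2}$. By Lemma \ref{compact}, their difference factors through the tensor product of the two Jacquet modules, where this character does not occur. Thus \eqref{localformula} holds for all $a$ and $b$.

We deform $b_\p^\pm$ to $\eta^\pm\cf_\p$, $\cf_\p$ to $\eta^+\cf_\p$, and $b_\p^\sharp$ to the spherical component. The corresponding sections are Iwahori-fixed and depend continuously on $z$, and hence so does $\mathcal B_\p$. The integral in \eqref{localformula} equals $(1-z^{\pm1})^{-1}$ in the second line. In the third line it equals $(1-z)^{-2}$ and $(1-z)^{-1}(1-z^{-1})^{-1}$ respectively. It remains to let $z\to1$.
\end{proof}

\subsection{Construction of the $p$-adic $L$-function}\label{construction}
At the primes dividing $\n$, let $W_0$ be the newvector of $\pi_E$, and let $W$ and $\Phi_\chi$ be the vectors with our standard components. The representations involved are irreducible and $\Psi_\n=\prod_{\q\mid\n}\Psi_\q$ is non-zero. So we can fix $x,x'\in\prod_{\q\mid\n}\GL_2(F_\q)$ such that $\Psi_\n(W_0,xW,x'\Phi_\chi)\neq0$ for trivial $\chi$.

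\begin{definition}
Let $B$ be a quotient of $R$. Let $h\in\Cusp_B$ and $h'\in\MM_B$ be eigenvectors for the centre and for $\OO_p^\times$, whose eigencharacters multiply to those of weight $t$. We put
\[
\langle h,h'\rangle=\lambda(xh\cdot x'h')\in B.
\]
\end{definition}

\begin{lemma}\label{relations}
Let $\p\mid p$. Whenever the pairings are defined, the following hold.
\begin{enumerate}
\item For a continuous character $\phi\colon\OO_\p^\times\to B^\times$ with $\phi(-1)=1$, we have $\langle\theta_\phi h,h'\rangle=\langle h,\theta_\phi h'\rangle$.
\item Suppose that $\p\in S$, and that $U_\p h=ch$ and $U_\p h'=c'h'$ for constants with $cc'=\alpha_\p$. Then $\langle h^{[\p]},h'^{[\p]}\rangle=u_\p\langle h,h'\rangle$.
\item Suppose in addition that $h^\sharp$ satisfies $U_\p h^\sharp=c(h^\sharp+h)$ and $(h^\sharp)^{[\p]}=h^{[\p]}$. Then $\langle h,h'\rangle=u_\p\langle h^\sharp,h'\rangle$. The same holds with the roles of the two arguments exchanged.
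\end{enumerate}
\end{lemma}
\begin{proof}
The operators at $\p$ commute with $x$ and $x'$, so we may ignore these. If $y_\p\in\p^n$, the terms of \eqref{product} satisfy $\xi y_\p\equiv-\xi'y_\p\pmod{\p^n}$. Letting $n\to\infty$ gives $e(\theta_\phi h\cdot h')=e(h\cdot\theta_\phi h')$, which proves (1).

Next we sort the terms of \eqref{product} according to whether $\xi y_\p$ is a unit. This gives $U_\p(hh')=U_\p(h^{[\p]}h'^{[\p]})+U_\p h\cdot U_\p h'$ for arbitrary $h$ and $h'$. By \eqref{lambdaU},
\[
\langle h^{[\p]},h'^{[\p]}\rangle=\langle h,h'\rangle-\boldsymbol\alpha_\p^{-1}\langle U_\p h,U_\p h'\rangle,
\]
and (2) follows. Applied to $h^\sharp$, the same identity reads
\[
u_\p\langle h,h'\rangle=u_\p\langle h^\sharp,h'\rangle-(1-u_\p)\langle h,h'\rangle,
\]
which is (3). The argument is symmetric in the two variables.
\end{proof}

Let $L^{(p)}$ denote the complex $L$-function without its Euler factors above $p$.

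\begin{proposition}\label{rankin}
There is a quotient $C$ of two elements of $\C[\Gamma]$, neither of which vanishes at the trivial character, with the following property. For trivial $\chi$ and for almost all other finite order $\chi$, and for all classical $\OO_p^\times$-invariant components $a$ and $b$,
\[
\big\langle g[a],\Eis_\chi[b]\big\rangle=C(\chi)\cdot\frac{L^{(p)}(E,\rho\otimes\chi,1)}{\Omega}\cdot\prod_{\p\mid p}\mathcal B_\p(a_\p,b_\p).
\]
\end{proposition}
\begin{proof}
On classical forms of weight two, $\lambda$ factors through the projection to $\pi_E$. The projector $e$ sends a component at $\p$ whose germ coefficient is $j$ to $j\cdot\alpha_\p^{\ord_\p}\cf_\p$. So, up to a non-zero constant, $\lambda$ is the pairing with the newvector away from $p$ times the functionals $j$ above $p$.

The Rankin--Selberg method \cite{Ja} now factors the left-hand side into local terms. The primes not dividing $\n p$ contribute the partial $L$-function of $\pi_E\times\pi_\rho\otimes\chi$ at the centre. The usual denominator $L(1,\eta^+/\eta^-)$ does not appear, because the Eisenstein series is normalized by its Fourier coefficients. Each real place contributes a non-zero multiple of $\int_0^\infty e^{-4\pi y}\,\mathrm dy$ that is independent of $\chi$. Each $\p\mid p$ contributes $\mathcal B_\p(a_\p,b_\p)$.

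Finally, $\Psi_\n(W_0,xW,x'\Phi_\chi)$ and the Euler factors of $L(E,\rho\otimes\chi,1)$ at $\n$ are rational functions of the values $\chi(\q)$, $\q\mid\n$. They are finite and non-zero at the trivial character. We collect them, together with the constants, in $C$.
\end{proof}

Write $\cf^\times=(\cf_\p^\times)_{\p\mid p}$. By the proof of Lemma \ref{measures} and the boundedness of $\lambda$, there is a bounded measure $\mu$ on $\Gamma$ with $\mu(\chi)=\langle g[\cf^\times],\Eis_\chi[\cf^\times]\rangle$.

\begin{definition}
We set $\mathscr L_p(E,\rho)=\mu/C$.
\end{definition}

A non-trivial finite order character of $\Gamma$ is ramified at every $\p\mid p$. So Proposition \ref{rankin}, Lemma \ref{compact} and \eqref{gamma} show that $\mathscr L_p(E,\rho)$ satisfies \eqref{interpolation}. This property characterizes it, because a bounded measure that kills almost all finite order characters is zero.

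\subsection{The weight variables}
We define
\[
\mathbf L(s,t)=\Big\langle g\big[(\exp(t_\p\ell_\p)\cf_\p^\times)_\p\big],\ \Eis_s[\cf^\times]\Big\rangle\in R.
\]
By construction,
\begin{equation}\label{specialization}
\mathbf L(s,0)=C(\chi_s)\cdot L_p(E,\rho,1+s).
\end{equation}
For a subset $J\subseteq S$ and signs $\kappa\in\{\pm1\}^J$, consider the quotient
\[
R_\kappa=R/\big(\eps_\p^{m_\p}:\p\in J\big),\qquad\text{where }\eps_\p=t_\p-\kappa_\p s.
\]
Let $\m_J$ be the ideal generated by $s$ and the $t_\p$ with $\p\in J$. We also put
\[
c_0=C(1)\cdot\prod_{\p\mid p}e_\p^*\cdot\frac{L(E,\rho,1)}{\Omega},\qquad c_1=c_0\cdot\prod_{\p\in S}\LI_\p(E)^{m_\p}.
\]

\begin{proposition}\label{restrictions}
For all $J$ and $\kappa$, the image of $\mathbf L$ in $R_\kappa$ lies in $\m_J^{m_J}R_\kappa$. If $J=S$, it is congruent to $c_1s^r$ modulo $\m^{r+1}R_\kappa$.
\end{proposition}
\begin{proof}
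Over $R_\kappa$ we choose the components
\[
(a_\p,b_\p)=\begin{cases}
\big((1+\eps_\p\ell_\p)\,a_\p^{\kappa_\p},\ b_\p^{\kappa_\p}\big)&\text{if }\p\in J,\\
\big(\exp(t_\p\ell_\p)\cf_\p^\times,\ \cf_\p^\times\big)&\text{if }\p\notin J.
\end{cases}
\]
Note that $\eps_\p=0$ if $m_\p=1$. By Theorem \ref{logforms}, followed by operators $\theta_\phi$ at the primes outside $J$, the function $g[a]$ belongs to $\Cusp_{R_\kappa}$. So $P=\langle g[a],\Eis_s[b]\rangle\in R_\kappa$ is defined.

For $\p\in J$ both forms are $U_\p$-eigenvectors. The product of their eigenvalues is $\zeta_\p^+$ if $\kappa_\p=1$ and $(\zeta_\p^+)^{-1}$ if $\kappa_\p=-1$, so it equals $\alpha_\p$ in both cases. By Lemma \ref{relations}(1), in the definition of $\mathbf L$ we can move the character $\exp(\kappa_\p s\ell_\p)$ from the first argument to the second. Lemma \ref{relations}(2) then gives
\begin{equation}\label{improved}
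\mathbf L=\prod_{\p\in J}u_\p\cdot P\qquad\text{in }R_\kappa.
\end{equation}

Put $J_2=J\cap S_2$ and expand $P=\sum_{T\subseteq J_2}P_T\,\eps_T$. Here $\eps_T=\prod_{\p\in T}\eps_\p$, and $P_T$ is a power series in $s$ and the $t_\p$ with $\p\notin J$. Fix $T$, and pass to the quotient in which $\eps_\p=0$ for all $\p\in J_2\setminus T$. Let $a'$ be obtained from $a$ by putting $a_\p^\sharp$ at these primes. Then $g[a']$ is again a $p$-adic form by Theorem \ref{logforms}. Lemmas \ref{relations}(3) and \ref{Linv}, applied one prime at a time, show that in this quotient
\begin{equation}\label{second}
P=s^{|J_2\setminus T|}\prod_{\p\in J_2\setminus T}(\kappa_\p v_\p)\cdot\big\langle g[a'],\Eis_s[b]\big\rangle.
\end{equation}
Thus $P_T$ is divisible by $s^{|J_2\setminus T|}$, and $P\in\m_J^{|J_2|}R_\kappa$. Since $u_\p\in(t_\p)$ and $|J|+|J_2|=m_J$, the first claim follows from \eqref{improved}.

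Now let $J=S$. Let $b'$ be obtained from $b$ by setting $s=0$ and putting $b_\p^\sharp$ at the primes of $T$. Lemma \ref{relations}(3), applied to the second argument, gives
\[
\big\langle g[a'],\Eis_0[b]\big\rangle=\eps_T\prod_{\p\in T}v_\p\cdot\big\langle g[a'],\Eis_0[b']\big\rangle,
\]
where $\Eis_0$ denotes the series at $s=0$. Because of the factor $\eps_T$, only the constant term of the last pairing matters. That term is a pairing of classical forms. By Proposition \ref{rankin} and Lemma \ref{values} it equals
\[
c_0\cdot(-1)^{|T|}\prod_{\p\in S\setminus S_2}(-\kappa_\p).
\]
Together with \eqref{second}, this determines the coefficient of $s^{|S_2\setminus T|}\eps_T$ in $P$. Summing over $T$ and using $v_\p(0)=-\LI_\p(E)$, we get
\[
P\equiv c_0\prod_{\p\in S\setminus S_2}(-\kappa_\p)\prod_{\p\in S_2}\big(-\LI_\p(E)\big)(\kappa_\p s-\eps_\p)\pmod{\m^{|S_2|+1}}.
\]
Finally we multiply by the factors $u_\p\equiv-\LI_\p(E)(\kappa_\p s+\eps_\p)\pmod{\m^2}$ of \eqref{improved}. A prime with $m_\p=1$ contributes $\LI_\p(E)s$. A prime with $m_\p=2$ contributes $\LI_\p(E)^2(s^2-\eps_\p^2)=\LI_\p(E)^2s^2$. This proves the second claim.
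\end{proof}

\begin{lemma}\label{hermite}
Let $H\in R$. Suppose that the image of $H$ in $R_\kappa$ lies in $\m_J^{m_J}R_\kappa$ for all $J$ and $\kappa$, and in $\m^{r+1}R_\kappa$ whenever $J=S$. Then $H\in\m^{r+1}$.
\end{lemma}
\begin{proof}
The hypotheses pass to homogeneous components. We may thus assume that $H$ is a homogeneous polynomial of degree at most $r$, and we must show that it is zero.

Let $I_\p$ be the operator that takes the remainder upon division by $Q_\p=(t_\p^2-s^2)^{m_\p}$ in the variable $t_\p$. These operators commute and preserve the degree of homogeneous polynomials. With $I_J=\prod_{\p\in J}I_\p$ we have
\[
H=\sum_{J\subseteq S}H_J,\qquad H_J=\prod_{\p\in S\setminus J}(1-I_\p)\,I_JH.
\]
A polynomial in the image of $I_J$ that vanishes in $R_\kappa$ for every $\kappa\in\{\pm1\}^J$ is zero, by the Chinese remainder theorem after inverting $s$. Moreover, $I_JH$ and $H$ have the same image in each such $R_\kappa$. For $J=S$ this image is zero, so $H_S=0$.

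For general $J$ we apply the same observation to the homogeneous components of $I_JH$ with respect to the variables $s$ and $(t_\p)_{\p\in J}$. It shows that $I_JH\in\m_J^{m_J}$. Division by $Q_\p$, for $\p\notin J$, is linear over the polynomials in these variables. Hence $H_J\in\m_J^{m_J}\prod_{\p\in S\setminus J}Q_\p$. If $J\ne S$, non-zero elements of this ideal have degree at least $m_J+2(r-m_J)>r$. So $H_J=0$.
\end{proof}

\subsection{The exceptional zero formula}
We can now prove Theorem \ref{thmA}.

\begin{theorem}\label{main}
In $\C_p[[s]]$ we have
\[
L_p(E,\rho,1+s)\equiv\prod_{\p\in S}\LI_\p(E)^{m_\p}\cdot\prod_{\p\mid p}e_\p^*\cdot\frac{L(E,\rho,1)}{\Omega}\cdot s^r\pmod{s^{r+1}}.
\]
\end{theorem}
\begin{proof}
By Proposition \ref{restrictions}, the series $H=\mathbf L-c_1s^r$ satisfies the hypotheses of Lemma \ref{hermite}. Hence $\mathbf L(s,0)\equiv c_1s^r\pmod{s^{r+1}}$. The claim follows from \eqref{specialization}, because $C(\chi_s)$ is a power series with non-zero constant term $C(1)$.
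\end{proof}

\end{document}
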